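# Quadratic differentials give all stability conditions on surface categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haiden, Katzarkov and Kontsevich asked whether every stability condition on the Fukaya category of a graded marked surface comes from a flat structure. We prove that it does. We then show that all bounded t-structures on the associated 3‑Calabi–Yau categories lift to the Fukaya category of the surface. It follows that the full stability space of the Bridgeland–Smith category of an unpunctured surface is connected. It also follows that the collapsed categories of Barbieri–Möller–Qiu–So, and Haiden's categories for differentials of finite area, have no further components beyond the known ones.

## 1. Introduction

### Previous results

For the following four families of categories, a space of quadratic differentials is known to be a union of connected components of the stability space. In each case it was left open whether there are other components.

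1. **Fukaya categories of surfaces.** Haiden–Katzarkov–Kontsevich [HKK] embed the space $\mathcal M(S)$ of flat structures on a graded marked surface $S$ as an open and closed subset of $\operatorname{Stab}\mathcal F(S)$. They ask whether the embedding is surjective. Takeda [T] proved this for fully stopped surfaces, where all cone angles are infinite. That case excludes every differential with an ordinary zero.

2. **Triangulated surfaces.** Bridgeland–Smith [BS] describe one component $\operatorname{Stab}^\circ$ for the 3‑Calabi–Yau category of a triangulated surface. For unpunctured surfaces, King–Qiu [KQ] identify it with a space $\mathrm{FQuad}^\circ$ of framed differentials and show that it is simply connected. The whole space is known to be connected for polygons [QW, AMY]. Keating–Smith–Wemyss [KSW, §4] record in 2026 that connectedness is not known for general unpunctured surfaces.

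3. **Collapsed surfaces.** Barbieri–Möller–Qiu–So [BMQS] treat zeros of higher order using Verdier quotients. They describe a "principal part" $\operatorname{Stab}^\bullet$ and leave the existence of "spurious components" open. The later extensions [CHQ, FL] also describe unions of components.

4. **Finite area.** Haiden [H] constructs 3‑Calabi–Yau categories $\mathcal C_{g,n}$. He identifies a component of their stability space with a space $\mathcal Q_{g,n}$ of differentials with simple zeros and $n$ simple poles.

Unexpected components do occur for other 3‑Calabi–Yau categories. Building on work of Nordskova, Ouchi–Yoshida [OY] find infinitely many components of the numerical stability space of a general quintic threefold.

### New results

We settle all four questions, the second for surfaces without punctures. We work over an algebraically closed field $k$. By $\operatorname{Stab}$ we mean the space of *all* locally finite stability conditions [Br]; the support property is not assumed.

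**Theorem A.** *For every graded marked surface $S$ of finite type with $\mathcal F(S)\neq0$, the map $\mathcal M(S)\to\operatorname{Stab}\mathcal F(S)$ is an isomorphism.*

Let $\mathbf S$ be a connected marked bordered surface without punctures. Let $T$ be a triangulation with at least one arc, and let $\mathcal D=\operatorname{pvd}\Gamma(Q_T,W_T)$ be its 3‑Calabi–Yau category. Write $\mathrm{EG}^\circ(\mathcal D)$ for the set of hearts reachable from the standard heart by simple tilts.

**Theorem B.** *The space $\operatorname{Stab}\mathcal D$ is connected. Hence it equals $\mathrm{FQuad}^\circ$ and is simply connected.*

For $I\subset T$, let $\mathcal D_I\subset\mathcal D$ be generated by the simple modules indexed by $I$. The collapsed categories $\mathcal D(\overline{\mathbf S}_{\mathbf w})$ of [BMQS] have the form $\mathcal D/\mathcal D_I$.

**Theorem C.** *For every $I\subsetneq T$ there is an isomorphism $\operatorname{Stab}(\mathcal D/\mathcal D_I)\cong\mathcal M(S_{G/I})$, where $S_{G/I}$ is the collapsed graded surface of §5.1. Up to the $\mathbb C$‑action, every stability condition on $\mathcal D/\mathcal D_I$ is supported on a quotient of a heart in $\mathrm{EG}^\circ(\mathcal D)$. In particular,*
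$$\operatorname{Stab}\mathcal D(\overline{\mathbf S}_{\mathbf w})=\operatorname{Stab}^\bullet\mathcal D(\overline{\mathbf S}_{\mathbf w}).$$

**Theorem D.** *Haiden's map $\mathcal Q_{g,n}\to\operatorname{Stab}\mathcal C_{g,n}$ is an isomorphism onto the whole space.*

As in [BMQS], we do not treat the Bridgeland–Smith categories of punctured surfaces, which correspond to double poles.

### Method and credits

For Theorem A we lift a stability condition to the universal cover. There the stable arcs behave like geodesics, and a Gauss–Bonnet argument shows that they cut the surface into Euclidean triangles and flat ends. The idea that the stable factors of an arc form a chain appears in [T].

Theorems B–D then follow from Theorem 4.1, which matches all bounded t‑structures of two categories related by a suitable adjunction. Such a relation between the two kinds of surface category is indicated in [HKK, §1.5]. Pushing stability conditions forward along the adjunction is due to Haiden [H, Theorem 4.2]. The converse is new; its lifting step is modelled on Shamash's construction for hypersurface rings [Sh].

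## 2. Conventions and quoted facts

We write $\operatorname{Hom}^i(X,Y)=\operatorname{Hom}(X,Y[i])$ and abbreviate Harder–Narasimhan to HN. A *heart* is the heart of a bounded t‑structure. If one heart contains another, they are equal. A heart is *finite* if it has finite length and finitely many simples.

A *simple‑minded collection* is a finite set of generators $X_i$ with $\operatorname{Hom}^{<0}(X_i,X_j)=0$ and $\operatorname{Hom}(X_i,X_j)=\delta_{ij}k$. Such a collection is the set of simples of a finite heart (see [KoY]).

A *graded marked surface* is a compact connected oriented surface $S$ with a line field $\eta$ and a nonempty marked set $M\subset\partial S$. The set $M$ is a finite union of disjoint circles and intervals. The triangulated category $\mathcal F(S)$ is generated by the graded, possibly immersed, arcs with ends on $M$ [HKK, §3]. If some boundary circles miss $M$, one adds a marked interval to each of them and takes the subcategory generated by the arcs ending on $M$.

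A *flat structure* $q$ identifies $S$, minus its unmarked boundary, with the real blow‑up of a complete half‑translation surface. Marked circles and intervals correspond to cone points of finite and infinite angle. The data include a homotopy class of homotopies from the horizontal line field to $\eta$. The space $\mathcal M(S)$ consists of isotopy classes of flat structures.

**The HKK theorem** [HKK, Theorem 5.3]. *Each $q\in\mathcal M(S)$ defines a stability condition $\sigma_q$. Its central charge is the period map, and each graded saddle connection of phase $\phi$ is semistable of phase $\phi$. The map $q\mapsto\sigma_q$ is an isomorphism onto a union of components.*

Until §3.5 we assume that the loop around each marked circle has positive degree. In a flat structure this degree is the cone angle divided by $\pi$. Under this assumption each $\operatorname{Hom}^i$ is finite dimensional. We use four standard facts.

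**(F1) Objects** [HKK, Theorem 4.3]. The indecomposable objects are classified by graded arcs and by graded closed curves with an indecomposable local system. We call the latter *bands*.

If there are unmarked circles, apply this in the larger category. The summands of an object of $\mathcal F(S)$ lie in $\mathcal F(S)$ whenever $\mathcal F(S)$ has a heart [LC], as it always will below. No summand ends on an added interval, because the added boundary arcs are orthogonal to $\mathcal F(S)$.

**(F2) Duality for closed curves.** For a band $B$ and any object $X$,
$$\dim\operatorname{Hom}^i(B,X)=\dim\operatorname{Hom}^{1-i}(X,B).$$
This is Poincaré duality in Floer theory. See [OPS] and [T, §2.2] for the description of morphisms by intersections.

**(F3) The universal cover** [HKK, §5.5]. Let $p:\widetilde S\to S$ be the universal cover. Its deck group $\Pi$ is free. There is an exact functor $p_*:\mathcal F(\widetilde S)\to\mathcal F(S)$ whose image contains all arcs, and
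$$\operatorname{Hom}(p_*X,p_*Y)=\bigoplus_{g\in\Pi}\operatorname{Hom}(X,gY),$$
compatibly with composition.

**(F4) Discs** [HKK]. Call the components of $p^{-1}(M)$ *vertices*. Up to isotopy and shift, an arc in $\widetilde S$ is determined by its two distinct end vertices, and we write it $uv$. The arcs between $n$ given vertices are the indecomposables of a full subcategory $D^b(A_{n-1})$. The category $\mathcal F(\widetilde S)$ is the union of these subcategories.

We draw finitely many vertices as points on the boundary of a round disc with horizontal line field, and we draw arcs as chords. A grading of a chord $X$ is a real lift $\psi(X)$ of its direction, in units of $\pi$.

A *corner* from $X$ to a different chord $Y$ is a sector, at a crossing or a common endpoint, swept counterclockwise from $X$ to $Y$. If its Euclidean angle is $\pi\alpha$, its *degree* is $\alpha+\psi(X)-\psi(Y)$. The space $\operatorname{Hom}^*(X,Y)$ is $k$ in this degree if there is such a corner, and is zero otherwise.

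At a crossing there are corners in both directions, and their degrees add up to $1$. Between $uv$ and $vw$ there is exactly one corner, and the cone of the corresponding morphism is $uw$.

## 3. Proof of Theorem A

Fix a stability condition $\sigma=(Z,\mathcal P)$ on $\mathcal F(S)$.

### 3.1. Lifting to the universal cover

**Lemma 3.1.** *Let $X$ be indecomposable. If a band $B$ is a summand of an HN factor of $X$, then $X\cong B$.*

*Proof.* Let $U$ be that factor. There are triangles $X'\to X_1\to U$ and $X_1\to X\to X''$, where $X'$ has larger phases than $U$ and $X''$ has smaller phases. Thus $\operatorname{Hom}(X',B)=0=\operatorname{Hom}(B,X'')$. By (F2),
$$\operatorname{Hom}^1(B,X')=0=\operatorname{Hom}^1(X'',B).$$
So the inclusion $B\to U$ lifts to $X_1$, and the projection $X_1\to U\to B$ extends to $X$. Hence $B$ is a summand of $X$. ∎

**Lemma 3.2.** *The subcategories $\widetilde{\mathcal P}(\phi)=\{X:p_*X\in\mathcal P(\phi)\}$ and the charge $Z\circ p_*$ satisfy the axioms of a stability condition $\tilde\sigma$ on $\mathcal F(\widetilde S)$. It is $\Pi$‑invariant, and each $\widetilde{\mathcal P}(\phi)$ has finite length.*

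*Proof.* Since $p_*$ is exact and faithful, only the existence of HN filtrations needs proof. Every object $X$ of $\mathcal F(\widetilde S)$ is a sum of arcs. By Lemma 3.1 the HN factors of $p_*X$ are sums of arcs, so they lie in the image of $p_*$. We induct on the number of these factors.

Let $f:p_*U\to p_*X$ be the first step of the filtration, of phase $\phi$. Every morphism from an object of $\mathcal P(\phi)$ to $p_*X$ factors uniquely through $f$.

Split $f$ into its finitely many components as in (F3). This shows that $f$ factors through $p_*(a)$ for some $a:U'\to X$ with $U'\in\widetilde{\mathcal P}(\phi)$, namely a finite sum of translates of $U$. Among all $a:U'\to X$ with $U'\in\widetilde{\mathcal P}(\phi)$ through which $f$ factors, choose one where $U'$ has the fewest indecomposable summands.

Write $f=p_*(a)s$ and $p_*(a)=fu$. Then $us=1$, so $1-su$ is an idempotent in the right ideal
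$$N=\{r\in\operatorname{End}(p_*U'):p_*(a)r=0\}.$$
This ideal is $\Pi$‑graded and finite dimensional. Its homogeneous elements of degree $g\ne1$ are nilpotent, because $\Pi$ is torsion free.

Its elements of degree $1$ are also nilpotent. Otherwise there would be a nonzero idempotent $e\in\operatorname{End}(U')$ with $ae=0$, contradicting minimality.

By Wedderburn's theorem, a finite‑dimensional algebra spanned by nilpotent elements is nilpotent. So $N$ is nilpotent and $su=1$. Thus $p_*\operatorname{Cone}(a)\cong\operatorname{Cone}(f)$, and induction applies to $\operatorname{Cone}(a)$. ∎

We also write $Z$ for $Z\circ p_*$.

### 3.2. Geodesic systems

Suppose that some graded arcs in $\widetilde S$ are declared *straight*, that this property is invariant under shifts, and that straight arcs have phases with $\phi(X[1])=\phi(X)+1$. For a corner $c$ from $X$ to $Y$ between straight arcs, define its *angle*
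$$\angle c=\deg c+\phi(Y)-\phi(X).$$
This does not depend on the gradings.

A *taut chain* is a sequence of vertices $v_0,\dots,v_n$ such that every $v_{i-1}v_i$ is straight, $v_{i-1}\neq v_{i+1}$, and the corner at each interior vertex $v_i$ has angle at least $1$. The straight arcs form a *geodesic system* if:

- **(G1)** every corner between straight arcs has positive angle;
- **(G2)** any two vertices are joined by a taut chain.

The saddle connections of a flat structure form a geodesic system. Here $\pi\angle c$ is the actual angle, and taut chains are geodesics in the metric completion of the universal cover.

**Lemma 3.3.** *The $\tilde\sigma$‑stable objects form a geodesic system.*

*Proof.* Stable objects are indecomposable, hence arcs. A corner $c$ gives a nonzero morphism $X\to Y[\deg c]$ between non‑isomorphic stable objects. This proves (G1).

Let $m(E)$ be the mass of $E$, that is, the sum of $|Z|$ over its HN factors. Mass is subadditive in exact triangles [I]. Here is a proof that needs no support property. Let $H^n_\theta$ denote cohomology for the heart $\widetilde{\mathcal P}(\theta,\theta+1]$. Then
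$$m(E)=\frac\pi2\int_0^1\sum_n\operatorname{Im}\big(e^{-i\pi\theta}Z(H^n_\theta E)\big)\,d\theta .$$
The integrand is subadditive by the long exact cohomology sequence. Therefore $d(u,v)=m(uv)$ satisfies the triangle inequality.

*Claim.* If $uv$ and $vw$ are stable and their corner has angle less than $1$, then $d(u,w)<d(u,v)+d(v,w)$.

Write the corner as a degree‑zero morphism $X\to Y$, so that $0<\phi(Y)-\phi(X)<1$. Its cone $W=uw$ lies in a non‑split triangle $Y\to W\to X[1]$. The phases of $W$ lie in $[\phi(Y),\phi(X)+1]$, an interval of length strictly between $0$ and $1$.

So the charge of each HN factor of $W$ is a nonnegative combination of $Z(Y)$ and $Z(X[1])$. If $m(W)=|Z(X)|+|Z(Y)|$, then only the two extreme phases occur. The first HN factor $U$ then has the same phase and charge as $X[1]$.

The composite $U\to W\to X[1]$ is nonzero, since $\operatorname{Hom}(U,Y)=0$. As $X[1]$ is stable and the charges agree, it is an isomorphism. This splits the triangle, a contradiction. The claim follows.

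Now fix vertices $u\ne v$. The rule $ab\mapsto a+b$ defines a homomorphism from $K_0(\mathcal F(\widetilde S))$ to the $\mathbb F_2$‑vector space on the vertices. Hence the graph formed by the stable factors of $uv$ contains a simple path $u=v_0,\dots,v_n=v$. This path satisfies
$$\sum_i d(v_{i-1},v_i)\le d(u,v).$$
By the triangle inequality and the claim, it is taut. ∎

**Lemma 3.4.** *In any geodesic system, the following hold in the chord picture.*

1. *A taut chain is an embedded path.*
2. *A straight arc that is not an edge of a taut chain meets the chain in at most one point, endpoints included.*
3. *If $uv$ is straight, the only taut chain from $u$ to $v$ is the single edge $uv$.*
4. *If a straight arc crosses an edge of a taut chain from $u$ to $v$, then it crosses $uv$.*

*Proof.* Put $f=\phi-\psi$. A corner from $X$ to $Y$ of Euclidean angle $\pi\alpha$ has $\angle c=\alpha+f(Y)-f(X)$.

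Consider an embedded $r$‑gon whose sides are segments of straight chords. If an interior angle consists of several corners, give it the sum of their angles. The terms involving $f$ cancel around the polygon, so its interior angles add up to $r-2$. They are all positive by (G1). Consequently:

> (∗) At least three interior angles of such a polygon are less than $1$.

If (1) fails, the first return of the chain to an earlier point produces an embedded polygon with at most one angle less than $1$. If (2) fails, two meeting points that are consecutive along the chain produce an embedded polygon with at most two such angles. Both contradict (∗).

Statement (3) follows from (1) and (2). In (4), the crossing is the only meeting point, so $u$ and $v$ lie strictly on opposite sides of the arc. ∎

### 3.3. Construction of the flat structure

In this subsection, straight means $\tilde\sigma$‑stable. A straight arc does not cross any of its $\Pi$‑translates. Indeed, the two arcs would have the same phase, so the two angles at the crossing would be positive integers with sum $1$.

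Choose a maximal $\Pi$‑invariant family $\mathcal A$ of pairwise non‑crossing straight arcs. It is the preimage of a system of disjoint, embedded, pairwise non‑isotopic arcs in $S$. Such a system is finite. By maximality, a straight arc that crosses no member of $\mathcal A$ belongs to $\mathcal A$.

Cut $\widetilde S$ along $\mathcal A$ into *regions*. The *sides* of a region are the arcs of $\mathcal A$ that bound it, and its *vertices* are the vertices that it touches.

**Lemma 3.5.** *Any two vertices of a region $R$ are joined by a taut chain of sides of $R$. Either $R$ is a triangle, or its sides form a finite or infinite path whose corners all have angle at least $1$.*

*Proof.* Let $u,v$ be vertices of $R$, and take a taut chain between them. The arc $uv$ crosses no member of $\mathcal A$. By Lemma 3.4(4), the edges of the chain cross no member of $\mathcal A$ either. So they belong to $\mathcal A$.

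If the chain visited a vertex beyond a side $s$ of $R$, it would leave and return through the two endpoints of $s$. This contradicts Lemma 3.4(3). So the chain consists of sides of $R$.

The sides therefore form a connected graph of valence at most two, which is a path or a cycle. In a path, the taut chain joining the two neighbours of a vertex passes through that vertex. Hence the angle there is at least $1$.

In a cycle, at least three angles are less than $1$ by (∗). If the cycle has length at least four, two of these angles occur at non‑adjacent vertices $v,w$. Any chain of sides joining the two neighbours of $v$ has $v$ or $w$ as an interior vertex, so it is not taut. Hence the cycle is a triangle. ∎

In the path case, let $R_0$ be the corresponding region of $S$. Let $L\subset\partial R_0$ be the union of its sides and marked segments. The preimage of $L$ in $R$ is connected, so $L$ is connected and $\pi_1L\to\pi_1R_0$ is onto. Thus $R_0$ is either a disc with one unmarked boundary interval or an annulus with one unmarked boundary circle.

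We now put a flat structure on each region of $S$.

*Triangles.* Grade the sides to form an exact triangle $X\to Y\to W\to X[1]$. Its three angles are the positive numbers
$$\phi(Y)-\phi(X),\qquad \phi(W)-\phi(Y),\qquad \phi(X)+1-\phi(W),$$
and $Z(Y)=Z(X)+Z(W)$. Use the Euclidean triangle with vertices $0,Z(X),Z(Y)$. It has exactly these angles, in units of $\pi$, and its sides have lengths $|Z(X)|,|Z(Y)|,|Z(W)|$.

*Other regions.* To each side $X$ attach a perpendicular half‑infinite strip of width $|Z(X)|$. At a corner of angle $\theta\geq1$, insert an infinite sector of angle $\pi(\theta-1)$ between the adjacent strips. In the disc case, add a sector of infinite angle at each end of the path.

These pieces glue to a complete flat surface whose real blow‑up is $S$ minus its unmarked boundary. Declare each edge $X$ to have direction $\pm e^{i\pi\phi(X)}$. This is consistent because $\angle c\equiv\phi(Y)-\phi(X)\pmod{\mathbb Z}$. We obtain a half‑translation structure.

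Each edge is now graded twice: for $\eta$ as an object, and for the horizontal line field by the number $\phi(X)$. Comparing the two gradings gives a homotopy between the line fields along the edges.

By the definition of $\angle$, each corner has the same degree for both gradings. So the homotopy extends over $M$. It then extends over the triangles, since $\pi_2(S^1)=0$, and over the other regions, since they retract onto $L$.

We have constructed $q\in\mathcal M(S)$ for which every $X\in\mathcal A$ is a saddle connection of phase $\phi(X)$ and period $Z(X)$. By Lemma 3.5 the graph $\mathcal A$ connects all vertices, so its arcs generate $\mathcal F(\widetilde S)$. Hence $\sigma$ and $\sigma_q$ have the same central charge.

### 3.4. Identification of the stability condition

**Lemma 3.6.** *The $\tilde\sigma$‑stable arcs are exactly the saddle connections of $q$, and they have the same phases.*

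*Proof.* We have two geodesic systems, both containing $\mathcal A$ with the same phases. Let $X=uv$ be straight for one of them, which we call the first system. We show that it is straight for the second, with the same phase. We induct on the number $n(X)$ of arcs of $\mathcal A$ that $X$ crosses, treating both choices of first system together.

Suppose $n(X)=0$. By Lemma 3.5, $u$ and $v$ are joined by a chain in $\mathcal A$ that is taut for both systems. By Lemma 3.4(3), $X\in\mathcal A$.

Suppose $n(X)>0$. Let $R$ be the region in which $X$ starts at $u$, and let $s$ be the side through which it leaves. If $R$ were not a triangle, the path of sides from $u$ up to and including $s$ would be a taut chain meeting $X$ twice. So $R$ is a triangle, and $u$ is the vertex opposite $s$. The same holds at $v$.

Take a chain from $u$ to $v$ that is taut for the second system, and let $Y$ be one of its edges. By Lemma 3.4(4), $Y$ crosses only arcs of $\mathcal A$ that $X$ crosses. If it crosses all of them, then it crosses $s$ but neither of the other sides of $R$, so it ends at $u$. It likewise ends at $v$, and then $Y=X$.

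Thus, if the chain has more than one edge, all its edges satisfy $n(Y)<n(X)$. By induction the chain is then taut for the first system, contradicting Lemma 3.4(3). So $X$ is straight for both systems.

Its two phases agree modulo $2$, because the central charges agree. By (G1) at the crossing with $s$, they lie in a common interval of length $1$. Hence they are equal. ∎

By Lemmas 3.2 and 3.6, each $\sigma$‑HN factor of an arc in $S$ is an iterated extension of saddle connections of the same phase. So every arc has the same HN filtration for $\sigma$ and for $\sigma_q$.

Now let $B$ be a band that is $\sigma$‑semistable of phase $\phi$. Suppose it is not $\sigma_q$‑semistable. By Lemma 3.1 its $\sigma_q$‑HN factors are sums of arcs. They are therefore $\sigma$‑semistable with the same phases, contradicting uniqueness of HN filtrations.

So $B$ is $\sigma_q$‑semistable, of some phase $\phi'\equiv\phi\pmod 2$. Since saddle connections generate, there is a graded saddle connection $Y$ with $\operatorname{Hom}(Y,B)\ne0$. By (F2), $\operatorname{Hom}(B,Y[1])\neq0$. Thus $\phi$ and $\phi'$ both lie in $[\phi(Y),\phi(Y)+1]$, and $\phi=\phi'$.

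By (F1), each slice of $\sigma$ is contained in the corresponding slice of $\sigma_q$. Hence $\sigma=\sigma_q$.

### 3.5. Circles of non‑positive degree

Call a marked circle *bad* if its loop has degree at most $0$. If there is one, then $\mathcal M(S)=\emptyset$. We show that there is no stability condition either.

Let $Y$ be an arc ending on a bad circle. Consider the objects $X$ for which $\bigoplus_{i\le n}\operatorname{Hom}^i(X,Y)$ is finite dimensional for every $n$. They form a triangulated subcategory. It contains all curves that do not end on a bad circle, but it does not contain $Y$.

So any stability condition would have a stable arc $X$ ending on a bad circle. The loop gives a non‑nilpotent endomorphism $t$ of $X$ of degree at most $0$. Negative degree contradicts stability. In degree $0$, the powers of $t$ lie in distinct summands in (F3), so $1-t$ is nonzero and not invertible. This also contradicts stability.

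This completes the proof of Theorem A. ∎

## 4. Lifting t‑structures

**Theorem 4.1.** *Let $F:\mathcal C\to\mathcal E$ be an exact functor with right adjoint $R$. Assume that $\mathcal C$ has a heart and that the image of $F$ generates $\mathcal E$ as a triangulated category. Assume that $\Phi$ is an autoequivalence of $\mathcal E$ with $\Phi^2\cong\mathrm{id}$, and that for all objects the unit and counit fit into triangles*
$$X[-3]\to X\to RFX\to X[-2],\tag{1}$$
$$\Phi E[-2]\to FRE\to E\to\Phi E[-1].\tag{2}$$
*Then:*

- *(a) every $E$ with $\operatorname{Hom}^{<0}(E,E)=0$ is isomorphic to $FX$ for some $X$;*
- *(b) $\mathcal H\mapsto F\mathcal H$ is a bijection between the hearts of $\mathcal C$ and those of $\mathcal E$, and $F:\mathcal H\to F\mathcal H$ is an exact equivalence;*
- *(c) $F$ induces an isomorphism $\operatorname{Stab}\mathcal C\cong\operatorname{Stab}\mathcal E$.*

*Proof.* Let $\ell(X,Y)=\inf\{i:\operatorname{Hom}^i(X,Y)\ne0\}$. In a category with a heart, $\ell>-\infty$.

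**Step 1: morphisms.** Triangle (1) gives exact sequences
$$\operatorname{Hom}^{i-3}(X,Y)\to\operatorname{Hom}^i(X,Y)\xrightarrow{F}\operatorname{Hom}^i(FX,FY)\to\operatorname{Hom}^{i-2}(X,Y).$$
So $F$ is bijective on $\operatorname{Hom}^i$ for $i\le\ell(X,Y)+1$. In particular $\ell(FX,FY)=\ell(X,Y)$, and $FX=0$ implies $X=0$.

**Step 2: pushing hearts forward.** Let $\mathcal H$ be a heart of $\mathcal C$. By Step 1, $F$ is fully faithful on $\mathcal H$, and $F\mathcal H$ is closed under extensions and has no negative morphisms. The cone of a morphism in $F\mathcal H$ is an extension of an object of $F\mathcal H$ by an object of $F\mathcal H[1]$.

Thus $F\mathcal H$ is an admissible abelian subcategory closed under extensions. By [BBD, 1.3.13–14] it is a heart of the subcategory it generates, which is $\mathcal E$. The functor $F$ is t‑exact for these hearts.

**Step 3: $\ell(E,\Phi E')=\ell(E,E')$ for all $E,E'$.** Apply $R$ to (2). The map $RFRE\to RE$ has the unit as a section, so its fibre is isomorphic to the cone of the unit. By (1), this gives $R\Phi E\cong RE$ for every $E$.

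Triangle (2) also gives exact sequences
$$\operatorname{Hom}^i(E,E')\to\operatorname{Hom}^i(RE,RE')\to\operatorname{Hom}^{i+2}(E,\Phi E')\to\operatorname{Hom}^{i+1}(E,E').$$
Suppose that $b=\ell(E,\Phi E')<\ell(E,E')$. Taking $i=b-2$ gives $\operatorname{Hom}^{b-2}(RE,RE')\ne0$. The same sequence with $\Phi E'$ in place of $E'$ gives $\operatorname{Hom}^{b-2}(RE,R\Phi E')=0$. This contradicts $R\Phi E'\cong RE'$.

The reverse strict inequality is excluded by exchanging $E'$ and $\Phi E'$.

**Step 4: lifting objects.** Suppose $\operatorname{Hom}^{<0}(E,E)=0$. By Step 3, $\operatorname{Hom}^{<0}(E,\Phi^nE)=0$ for all $n$. Put $E_n=\Phi^nE[1-3n]$. We construct objects $X_n$, for $n\ge1$, with
$$FX_n\cong E\oplus E_n.$$
Take $X_1=RE$. This works because (2) splits.

Given $X_n$, the projection $FX_n\to E_n$ is adjoint to a morphism $X_n\to RE_n$. Let $X_{n+1}$ be its fibre. The composite $FX_n\to FRE_n\to E_n$ is the projection, so the octahedral axiom gives a triangle
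$$FX_{n+1}\to E\to\Phi E_n[-2].$$
The second arrow is an element of $\operatorname{Hom}^{-1-3n}(E,\Phi^{n+1}E)=0$. Hence $FX_{n+1}\cong E\oplus E_{n+1}$.

Fix a pair of hearts as in Step 2. Choose $a$ with $E\in\mathcal E^{\le a}$, and then choose $n$ with $E_n\in\mathcal E^{>a}$. By t‑exactness, $F(\tau_{\le a}X_n)\cong E$. This proves (a).

**Step 5: pulling hearts back.** Let $\mathcal K$ be any heart of $\mathcal E$, and put $\mathcal H=\{X:FX\in\mathcal K\}$. By (a), $F\mathcal H=\mathcal K$. By Step 1, $\mathcal H$ has no negative morphisms.

Let $X\ne0$ be an object of $\mathcal C$. The lowest nonzero truncation of $FX$ is a morphism $FY[n]\to FX$ with $Y\in\mathcal H$. We have $\ell(Y[n],X)=\ell(FY[n],FX)\ge0$, so by Step 1 it lifts to a morphism $Y[n]\to X$. The image under $F$ of its cone has fewer nonzero cohomology objects than $FX$.

By induction, $X$ has a finite filtration with factors in $\mathcal H[n_j]$, where $n_1>n_2>\cdots$. So $\mathcal H$ is a heart [Br, Lemma 3.2]. Any heart of $\mathcal C$ with image $\mathcal K$ is contained in $\mathcal H$, hence equals it. This proves (b).

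A stability condition is a heart together with a stability function having the HN property. So (b) gives a bijection of stability conditions and identifies the Grothendieck groups. The functor $F$ preserves HN filtrations and identifies the subcategories $\mathcal P(J)$ for intervals $J$ of length less than $1$. The bijection therefore preserves local finiteness, central charges and the distance between slicings. This proves (c). ∎

## 5. The Calabi–Yau categories and their quotients

### 5.1. Ribbon graphs

A *graded ribbon graph* $G$ consists of:

- a finite set of half‑edges;
- a free involution $h\mapsto\bar h$, whose orbits are the edges;
- a permutation $s$, whose orbits are the vertices;
- integers $d(h)\geq1$.

Form a quiver with one node for each edge, and with an arrow $a_h$ of degree $d(h)$ from the edge of $h$ to the edge of $s(h)$. Let $A(G)$ be its path algebra modulo the relations $a_{h'}a_h=0$ for $h'\ne s(h)$. For such an algebra $A$, regarded as a dg algebra with zero differential, let $\operatorname{tri}A\subset D(A)$ be the triangulated subcategory generated by the modules $e_iA$.

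Thicken $G$ to a surface, remove a disc around each vertex, and mark the resulting circles. Grade the surface and the edges so that the boundary path from $h$ to $s(h)$ has degree $d(h)$. Call the result $S_G$. The edges generate its Fukaya category and bound no polygon, so there are no higher products. Thus
$$\mathcal F(S_G)=\operatorname{tri}A(G).$$
The edges form a simple‑minded collection. If $G$ is disconnected, we work component by component.

Every flat structure $q$ on $S_G$ has infinite area. After a generic rotation it is *saddle‑free*, meaning that it has no horizontal saddle connection. It is then a union of horizontal strips and half‑planes. The saddle connections crossing the strips form a simple‑minded collection, consisting of the simples of the heart of $\sigma_q$ [HKK, §§2.4 and 6].

For a set $I$ of edges, define $G/I$ as follows. Its half‑edges are those outside $I$. Given such a half‑edge $h=h_1$, put $h_{j+1}=\overline{s(h_j)}$ as long as $s(h_j)$ belongs to an edge in $I$. This process stops at some $h_r$, because $h\mapsto\overline{s(h)}$ is a permutation. Set
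$$s'(h)=s(h_r),\qquad d'(h)=1+\sum_{j=1}^r\big(d(h_j)-1\big).$$
Geometrically, $S_{G/I}$ is obtained by cutting $S_G$ along $I$, marking the cuts, and discarding pieces that contain no edge.

**Lemma 5.1.** *The Verdier quotient of $\operatorname{tri}A(G)$ by the edges in $I$ is equivalent to $\operatorname{tri}A(G/I)$.*

*Proof.* By [Dr], the quotient is obtained by freely adjoining loops $\varepsilon_i$ of degree $-1$, for $i\in I$, with $d\varepsilon_i=e_i$. Send the arrow of $A(G/I)$ at $h$ to the cocycle $a_{h_r}\varepsilon\cdots\varepsilon\, a_{h_1}$. This respects degrees and relations. We check that it is a quasi‑isomorphism on morphisms between edges outside $I$.

The morphism complex splits according to the underlying sequence of arrows. Each summand is a tensor product over the junctions between consecutive arrows, with the following factors.

| Junction | The two arrows have nonzero product | Their product is zero |
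|---|---|---|
| outside $I$ | $k$ | $0$ |
| in $I$ | $k[\varepsilon]$, which is acyclic | $k[\varepsilon]/k$, with cohomology $k\varepsilon$ |

The surviving cohomology classes are exactly the images of the nonzero paths of $A(G/I)$. ∎

### 5.2. The adjunction

Let $G$ be the dual graph of the triangulation $T$. It has one vertex for each triangle and one edge for each arc. Let $d(h)$ be one plus the number of boundary sides of the triangle lying between $h$ and $s(h)$.

In $A=A(G)$, the full turn $C_h$ around a vertex, starting at $h$, has degree $3$. Choose signs $\epsilon(h)=\pm1$ with $\epsilon(\bar h)=-\epsilon(h)$, and put
$$z=\sum_h\epsilon(h)C_h.$$
The element $z$ is not a zero divisor. It satisfies $za=\theta(a)z$, where $\theta$ is the involution of $A$ given by $\theta(a_h)=\epsilon(h)\epsilon(s(h))\,a_h$. Let $B=A/zA$.

The category $\mathcal D$ is generated by the simple modules of the Ginzburg algebra. Their Ext algebra has a basis consisting of the idempotents and the duals of the Ginzburg generators. Its $A_\infty$‑products are dual to the Ginzburg differential [KY, Appendix]. Since $W_T$ is cubic, only the binary product is nonzero.

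This algebra is $B$. The arrows $a$ of $Q_T$ give the paths of degree $1$, and the arrows $a^*$ give the complementary paths of degree $2$. The term $\sum[a,a^*]$ in the differential says that both full turns at an edge equal its degree‑$3$ class, that is, $C_h=C_{\bar h}$. Thus $\mathcal D\simeq\operatorname{tri}B$. (The opposite module convention only reverses the orientation of $\mathbf S$.)

**Proposition 5.2.** *For every $I\subsetneq T$, the functor $F=-\otimes^L_AB$ induces a functor $\mathcal F(S_{G/I})\to\mathcal D/\mathcal D_I$ that satisfies the hypotheses of Theorem 4.1.*

*Proof.* First let $I=\emptyset$. The right adjoint $R$ is restriction of scalars. It lands in $\operatorname{tri}A$, because $e_iB$ is the cone of $z:e_iA[-3]\to e_iA$.

On modules over $A$ or $B$, let $\Phi$ be the twist by the involution $a\mapsto(-1)^{|a|}\theta(a)$. Up to isomorphism, $\Phi$ replaces the matrix $(a_{ij})$ of a twisted complex by $(-\theta(a_{ij}))$. Multiplying the generators of a twisted complex by $z$ raises their degrees by $3$ and replaces its matrix by $(\theta(a_{ij}))$. Therefore
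$$X\otimes_AzA\cong\Phi X[-3],\qquad E\otimes_B(zA/z^2A)\cong\Phi E[-3].$$

The bimodule complex $B\otimes^L_AB$ has $\operatorname{Tor}_0=B$, $\operatorname{Tor}_1=zA/z^2A$, and no other homology. Tensoring its truncation triangle with $E$ gives (2).

The exact sequence $0\to zA\to A\to B\to0$ gives a triangle $\Phi X[-3]\to X\to RFX$. To obtain (1), it remains to show that $\Phi X\cong X$.

By (F1) we may assume that $X$ is an arc or a band. Its twisted complex is then a linear or cyclic sequence of edges joined by boundary paths. The functor $\Phi$ multiplies a boundary path between half‑edges $h$ and $h'$ by $-\epsilon(h)\epsilon(h')$.

For an arc, these signs can be removed by rescaling the generators. A band with $n$ edges has $n$ boundary paths, and each edge contributes $\epsilon(h)\epsilon(\bar h)=-1$. So its monodromy is multiplied by $(-1)^n(-1)^n=1$. This proves (1).

For general $I$, the functors $F$, $R$ and $\Phi$ preserve the subcategories generated by $I$. The adjunction and both triangles therefore descend to the Verdier quotients. Lemma 5.1 identifies the source with $\mathcal F(S_{G/I})$, which has a heart. The image of $F$ contains the generators $e_iB$. ∎

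Theorems A and 4.1 now give
$$\operatorname{Stab}(\mathcal D/\mathcal D_I)\cong\mathcal M(S_{G/I}).\tag{3}$$

### 5.3. Proof of Theorem B

By (3), we must show that $\mathcal M(S_G)$ is connected.

Let $\Delta\subset\mathbf S$ contain one point in each triangle, so that $|\Delta|\ge2$. Let $\mathrm{FQuad}$ be the space of differentials $q$ with simple zeros, together with a framing $\psi$ by $(\mathbf S,\Delta)$. Fix a saddle‑free point $(q_0,\psi_0)$ with triangulation $T$. Its real blow‑up at the zeros is the graded surface $S_G$.

Let $\mathrm{SBr}$ be the surface braid group of $\Delta$. Let $\mathrm{AJ}:\mathrm{SBr}\to H_1(\mathbf S)$ send a braid to the sum of its strands. We use two known facts.

- Every component of $\mathrm{FQuad}$ contains $(q_0,\psi_0\beta)$ for some $\beta\in\mathrm{SBr}$. This follows from the connectedness of the flip graph [Ha] and from [BMQS, Lemma 4.1, Proposition 4.8].
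- If $\mathrm{AJ}(\beta)=0$, then $(q_0,\psi_0\beta)$ lies in the component of $(q_0,\psi_0)$. See [Q] and [BMQS, Lemma 5.7, Theorem 5.8].

A framed differential gives a line field on $\mathbf S\setminus\Delta$. Along each boundary circle $\partial_i$, this field turns monotonically relative to the boundary and is normal to it exactly at the marked points. Comparison with $(q_0,\psi_0)$ therefore gives a class in $H^1(\mathbf S\setminus\Delta,\partial\mathbf S)$. It vanishes on small loops around $\Delta$, so it defines a locally constant invariant
$$\delta(q,\psi)\in H^1(\mathbf S,\partial\mathbf S)\cong H_1(\mathbf S).$$

Pushing a simple zero across a path changes the winding along that path by one half‑turn. Hence $\delta(q_0,\psi_0\beta)=\pm\mathrm{AJ}(\beta)$. Rotating the framing in a collar of $\partial_i$ through one marked point adds one half‑turn across the collar. Hence it changes $\delta$ by $\pm[\partial_i]$.

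Now take a point of $\mathcal M(S_G)$. By [HKK, §2.5] it is a meromorphic differential $q$. The orders of its zeros and poles are determined by the line field, so they agree with those of $q_0$. After an isotopy, its marking extends to a framing $\psi$.

The two line fields are freely homotopic. So $\delta(q,\psi)$ lies in the kernel of $H^1(\mathbf S,\partial\mathbf S)\to H^1(\mathbf S)$, which is spanned by the classes $[\partial_i]$. Collar rotations do not change the point of $\mathcal M(S_G)$, so we may arrange that $\delta(q,\psi)=0$.

By the two facts above, $(q,\psi)$ is now joined to $(q_0,\psi_0)$ by a path in $\mathrm{FQuad}$. Transporting the homotopy of line fields gives a path in $\mathcal M(S_G)$ that ends at a shift of $q_0$. All shifts of $q_0$ lie in its $\mathbb C$‑orbit. Hence $\mathcal M(S_G)$ is connected.

The remaining assertions follow from [BS, KQ]. ∎

**Corollary 5.3.** *Every finite heart of $\mathcal D$ belongs to $\mathrm{EG}^\circ(\mathcal D)$.*

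*Proof.* A finite heart supports a nonempty open set of stability conditions. The stability conditions supported on hearts in $\mathrm{EG}^\circ(\mathcal D)$ are dense in $\operatorname{Stab}^\circ\mathcal D$ [BMQS, Lemma 4.1, Theorem 7.1]. By Theorem B, this component is the whole space. ∎

### 5.4. Proof of Theorem C

The first assertion is (3). For the second we use the following case of Jin's simple‑minded reduction [J], for which we include a proof.

Let $\mathcal H_I$ be the standard heart of $\mathcal D_I$. It is the module category of a quotient of the Jacobian algebra, which is finite dimensional [LF]. Put
$$\mathcal Z=\{Y\in\mathcal D:\operatorname{Hom}^{\le0}(\mathcal H_I,Y)=0=\operatorname{Hom}^{\le0}(Y,\mathcal H_I)\}.$$

**Lemma 5.4.** *Every object of $\mathcal D/\mathcal D_I$ is isomorphic to the image of an object of $\mathcal Z$. For $Y,Y'\in\mathcal Z$ and $j\le0$, the quotient functor is bijective on $\operatorname{Hom}^j(Y,Y')$.*

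*Proof.* Suppose that $\operatorname{Hom}^{<n}(\mathcal H_I,E)=0$, which holds for $n\ll0$. The functor $\operatorname{Hom}^n(-,E)$ on $\mathcal H_I$ is then left exact with finite‑dimensional values. So it is represented by some $U\in\mathcal H_I$, with universal element $u:U[-n]\to E$.

For $W\in\mathcal H_I$, the induced map $\operatorname{Hom}^1(W,U)\to\operatorname{Hom}^{n+1}(W,E)$ is injective. Indeed, if an extension $U\to U'\to W$ lies in its kernel, then $u$ extends to $U'$, and universality splits the extension. It follows that $\operatorname{Hom}^{\le n}(\mathcal H_I,\operatorname{Cone}u)=0$.

Repeating this finitely often, we achieve $\operatorname{Hom}^{\le0}(\mathcal H_I,E)=0$ without changing the image of $E$ in the quotient.

The dual procedure replaces $E$ by the fibre of a morphism $E\to U[n]$ with $n\le0$. After finitely many steps it achieves $\operatorname{Hom}^{\le0}(E,\mathcal H_I)=0$. It preserves the first condition, because $\operatorname{Hom}^{\le0}(\mathcal H_I,U[n-1])=0$. This proves the first assertion.

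For the second, put $Y''=Y'[j]$. Then
$$\operatorname{Hom}(Y,\mathcal D_I^{\ge0})=0=\operatorname{Hom}(\mathcal D_I^{\le0},Y'').$$
A morphism $Y\to Y''$ that vanishes in the quotient factors through some $W\in\mathcal D_I$. It then factors through $\tau_{<0}W$, so it is zero. This proves injectivity.

Represent a morphism in the quotient by a roof $Y\xrightarrow{f}Y_1\leftarrow Y''$, where the second arrow has cone $W\in\mathcal D_I$. The composite $Y\to W$ factors through $\tau_{<0}W$. The map $\tau_{<0}W\to W$ lifts to $Y_1$, since $\operatorname{Hom}(\tau_{<0}W,Y''[1])=0$.

Subtract the resulting composite $Y\to\tau_{<0}W\to Y_1$ from $f$. This does not change the morphism in the quotient, and the new map lifts to $Y''$. This proves surjectivity. ∎

Let $\sigma\in\operatorname{Stab}(\mathcal D/\mathcal D_I)$. By (3) and §5.1, after a rotation its heart $\overline{\mathcal H}$ is generated by a simple‑minded collection. Lift the members of this collection to objects $Y_j\in\mathcal Z$.

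By Lemma 5.4, the $Y_j$ together with the simples of $\mathcal H_I$ form a simple‑minded collection in $\mathcal D$. Its heart $\mathcal H$ is finite, so it lies in $\mathrm{EG}^\circ(\mathcal D)$ by Corollary 5.3.

The subcategory $\mathcal H\cap\mathcal D_I=\mathcal H_I$ is Serre in $\mathcal H$. Hence the image of $\mathcal H$ in $\mathcal D/\mathcal D_I$ is a heart [BMQS, Proposition 6.2]. It contains $\overline{\mathcal H}$, so it equals $\overline{\mathcal H}$.

By definition, $\operatorname{Stab}^\bullet$ consists of the $\mathbb C$‑translates of stability conditions supported on such quotient hearts. So $\sigma\in\operatorname{Stab}^\bullet$. ∎

### 5.5. Proof of Theorem D

We recall Haiden's construction [H, §§2–3]. Let $S$ be the real blow‑up, at all zeros and poles, of a differential in $\mathcal Q_{g,n}$. Then $\mathcal Q_{g,n}=\mathcal M(S)$.

The category $\mathcal F(S)$ has an extra $\mathbb Z/2$‑grading, given by orientations of the line field. It has a curved deformation over $k[[t]]$, where $t$ has degree $-1$ and is odd for the extra grading. Let $\Phi$ be the involution defined by the extra grading.

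Reduction modulo $t$ gives a functor $L:\mathcal C_{g,n}\to\mathcal F(S)$. Its right adjoint $F$ is given by the Koszul complex of $t$, and the image of $F$ generates $\mathcal C_{g,n}$. The counit fits into a triangle
$$\Phi X[2]\to LFX\to X\to\Phi X[3].$$
Moreover $\Phi X\cong X$, because the line field is orientable along every graded curve. These are the inputs to Haiden's transfer theorem; see [H, Proposition 2.13, Lemma 3.9, §4.3].

For $E\in\mathcal C_{g,n}$, multiplication by $t$ is a closed morphism $\Phi E[1]\to E$. The morphism complexes are topologically free over $k[[t]]$, so the cone of this morphism represents $\operatorname{Hom}(L(-),LE)$. Hence the unit fits into a triangle
$$\Phi E[1]\to E\to FLE\to\Phi E[2].$$

In the opposite categories, these two triangles are (1) and (2). The conclusions of Theorem 4.1 are unchanged on passing to opposite categories. So $F$ induces an isomorphism $\operatorname{Stab}\mathcal F(S)\cong\operatorname{Stab}\mathcal C_{g,n}$. Haiden's map is the composite of this isomorphism with $q\mapsto\sigma_q$, which is an isomorphism by Theorem A. ∎

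## References

- [AMY] T. Adachi, Y. Mizuno, D. Yang, *Discreteness of silting objects and t‑structures in triangulated categories*, Proc. Lond. Math. Soc. 118 (2019).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BMQS] A. Barbieri, M. Möller, Y. Qiu, J. So, *Quadratic differentials as stability conditions: collapsing subsurfaces*, arXiv:2212.08433.
- [Br] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
- [BS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).
- [CHQ] M. Christ, F. Haiden, Y. Qiu, *Perverse schobers, stability conditions and quadratic differentials I, II*, arXiv:2303.18249, arXiv:2407.00154.
- [Dr] V. Drinfeld, *DG quotients of DG categories*, J. Algebra 272 (2004).
- [FL] L. Fan, S. Lu, *Categorical realization of collapsing subsurfaces and perverse schobers*, arXiv:2510.00104.
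- [H] F. Haiden, *3‑d Calabi–Yau categories for Teichmüller theory*, arXiv:2104.06018.
- [Ha] A. Hatcher, *On triangulations of surfaces*, Topology Appl. 40 (1991).
- [HKK] F. Haiden, L. Katzarkov, M. Kontsevich, *Flat surfaces and stability structures*, Publ. Math. IHÉS 126 (2017).
- [I] A. Ikeda, *Mass growth of objects and categorical entropy*, Nagoya Math. J. 244 (2021).
- [J] H. Jin, *Reductions of triangulated categories and simple‑minded collections*, J. Lond. Math. Soc. 107 (2023).
- [KoY] S. Koenig, D. Yang, *Silting objects, simple‑minded collections, t‑structures and co‑t‑structures for finite‑dimensional algebras*, Doc. Math. 19 (2014).
- [KQ] A. King, Y. Qiu, *Cluster exchange groupoids and framed quadratic differentials*, Invent. Math. 220 (2020).
- [KSW] A. Keating, I. Smith, M. Wemyss, *Splitting symplectic monodromy*, arXiv:2601.20438.
- [KY] B. Keller, D. Yang, *Derived equivalences from mutations of quivers with potential*, Adv. Math. 226 (2011).
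- [LC] J. Le, X.‑W. Chen, *Karoubianness of a triangulated category*, J. Algebra 310 (2007).
- [LF] D. Labardini‑Fragoso, *Quivers with potentials associated to triangulated surfaces*, Proc. Lond. Math. Soc. 98 (2009).
- [OPS] S. Opper, P.‑G. Plamondon, S. Schroll, *A geometric model for the derived category of gentle algebras*, arXiv:1801.09659.
- [OY] G. Ouchi, T. Yoshida, *Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions*, arXiv:2610.41344.
- [Q] Y. Qiu, *Decorated marked surfaces: spherical twists versus braid twists*, Math. Ann. 365 (2016).
- [QW] Y. Qiu, J. Woolf, *Contractible stability spaces and faithful braid group actions*, Geom. Topol. 22 (2018).
- [Sh] J. Shamash, *The Poincaré series of a local ring*, J. Algebra 12 (1969).
- [T] A. Takeda, *Relative stability conditions on Fukaya categories of surfaces*, arXiv:1811.10592.
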